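\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\LL}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\DM}{{\rm DM}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Hom}{{\rm Hom}}

\begin{document}

\title[Motivic divisibility]{Motivic divisibility and Weyl differencing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth cubic hypersurface of dimension $N$, with primitive Chow
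motive $M$. We show that $M\otimes M$ is divisible by
$\LL^{\lceil N/2\rceil-1}$, where $\LL$ is the Lefschetz motive.
Asymptotically this is three quarters of the exponent predicted by the
Ax-Katz theorem; the known exponent was of order $\sqrt N$. Voevodsky's
nilpotence conjecture follows for the cycles on $Y$ of dimension or
codimension $\le (N-3)/4$. More generally, for a scheme defined by equations
of degree $\le d$ in $n$ variables, with arbitrary singularities, we show that
a fixed power has the motivic divisibility known in degree $d-1$, up to a loss
independent of $n$. Iterating, we bound from below, linearly in $n$, a motivic
invariant which is at most the Hodge type and at most the exponent of
$q$-divisibility of the Frobenius eigenvalues.
\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\A^n$ be defined over a field $k$ by $r$ equations of degrees
$d_1,\ldots,d_r\ge1$, and put
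\begin{equation}\label{mu}
\mu:=\max\Bigl(0,\Bigl\lceil\frac{n-\sum_j d_j}{\max_j d_j}\Bigr\rceil\Bigr).
\end{equation}
For $k=\F_q$, Ax \cite{Ax} and Katz \cite{Ka} proved that $q^\mu$ divides
$|X(\F_q)|$. Esnault and Katz \cite{EK} deduced that $q^\mu$ divides each
eigenvalue of Frobenius on each compact $\ell$-adic cohomology group of $X$.
For $k=\C$, the compact cohomology of $X$ has Hodge type $\ge\mu$, by
\cite{DD}, \cite{ENS} and \cite{EK}, 5.3. It is suggested in \cite{EK}, 5.3,
that both facts reflect a single motivic invariant of $X$. The expectation is
that the motive with compact supports of $X$ is divisible by $\LL^\mu$, where
$\LL$ is the Lefschetz motive. For the cone over a smooth complete
intersection $Y$, this would give the coniveau predicted by the generalized
Hodge conjecture. It would also give the conjecture \cite{Pa}, 1.9, that
$\CH_j(Y)\otimes\Q=\Q$ for $j<\mu$.

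Little of this is known. The proofs of the Ax-Katz theorem are $p$-adic, and
its cohomological refinements take it as their starting point, cf.\
\cite{WZ}. The problem of finding a motivic proof is posed in \cite{BER}, 1.4.
Bloch, Esnault and Levine \cite{BEL} found one for the first power of $q$, for
hypersurfaces. For higher powers the available method is Roitman's, which
produces cycles from linear spaces. It was developed by Paranjape \cite{Pa},
Esnault-Levine-Viehweg \cite{ELV}, Lewis, Otwinowska \cite{Ot} and
Hirschowitz-Iyer \cite{HI}. For a hypersurface of degree $d\ge3$ it reaches an
exponent of order $n^{1/(d-1)}$, and it stops there, because the general
hypersurface contains no linear spaces of a larger order of magnitude. Thus
already for cubics one expects $n/3$ and one has about $\sqrt{6n}$.

In this note we obtain motivic divisibility which is linear in $n$, by passing
to powers of $X$. A general polynomial $f$ of degree $d$ keeps its degree on
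every large linear space. But for any constants $y_1,y_2$, the polynomial
$y_1f(x_1)+y_2f(x_2)$ has degree $\le d-1$ on each member of a family of
parallel $n$-planes which fills $\A^{2n}$. This is Weyl's differencing.
Browning-Sawin \cite{BS} and Bilu-Browning \cite{BB} have given it geometric
and motivic forms, in order to bound cohomological degrees and weights from
above. We use it to bound divisibility from below. The results are as follows.
\begin{itemize}
\item[1)] If the equations have degree $\le3$, a power of $X$ with at most
$r+1$ factors has its motive divisible by $\LL^{\lceil n/2\rceil-r(r+1)}$. In
degree $d\ge4$ the exponent is of order $n^{1/(d-2)}$ (Theorem \ref{main}).
\item[2)] For every smooth cubic hypersurface $Y$ of dimension $N$, the tensor
square of the primitive cohomology is supported in codimension
$\lceil N/2\rceil-1$ on $Y\times Y$. Every numerically trivial cycle $z$ on
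$Y$ of dimension or codimension $\le(N-3)/4$ satisfies $z\times z=0$ in the
rational Chow group (Corollary \ref{cubic}). This proves Voevodsky's
nilpotence conjecture \cite{Vo} in about half of all codimensions.
\item[3)] In every degree $d$, a motivic invariant $\gamma(X)$ satisfies
$\gamma(X)\ge n/2^{d-1}-r$. It is a lower bound for both the Hodge type and
the divisibility of Frobenius eigenvalues (Theorem \ref{gamma}).
\end{itemize}
As far as we know, these are the first motivic bounds linear in $n$ for
general equations of degree $\ge3$. For cubic hypersurfaces, Voevodsky's
conjecture was known in small dimension \cite{OP}, for special equations
\cite{La}, and in the range of order $\sqrt N$ reached by linear spaces; see
\cite{Kahn} for the state of the conjecture in general.

We do not prove the expected divisibility of $X$ itself by $\LL^\mu$, and our
constants are smaller than those of \eqref{mu}. What is new concerns motives
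and algebraic cycles. The consequences for eigenvalues and Hodge numbers are
weaker than the known theorems, which we do not use.

\section{Statement of results: the affine case}

We fix an algebraically closed field $k$ of any characteristic. A variety is a
separated scheme of finite type over a field. Motives and Chow groups have
rational coefficients. For a variety $S$ we write $\DM(S)$ for the category of
constructible Beilinson motives \cite{CD}, with unit $\one$, and we put
$\LL:=\one(-1)[-2]$. For a variety $a:X\to{\rm Spec}(k)$ we put
\begin{equation}
h_c(X):=a_!\one\in\DM(k).
\end{equation}
This is the motive whose realizations are the compact cohomology of $X$.

For $c\in\Z$, let $\sE^c(S)$ be the smallest thick subcategory of $\DM(S)$
which contains $f_!\one\otimes\LL^c$ for every morphism of varieties
$f:Y\to S$. Thus $\sE^0(k)$ is the category of effective motives, and
$\sE^c(k)=\sE^0(k)\otimes\LL^c$. We say that $X$ is \emph{divisible by}
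$\LL^c$ if $h_c(X)\in\sE^c(k)$.

Let $f_1,\ldots,f_r\in k[X_1,\ldots,X_n]$, with $n,r\ge1$. For
$J\subset\{1,\ldots,r\}$ put
\begin{equation}
X_J:=\{f_j=0\text{ for }j\in J\},\qquad
S_J:=X_J\cap\{f_j\ne0\text{ for }j\notin J\}.
\end{equation}
We say that a locally closed subscheme of $\A^n$ is \emph{defined by}
$f_1,\ldots,f_r$ if its underlying set is a union of some of the $S_J$. This
includes the common zeros of any list of monomials in the $f_j$, and their
complements, which are the schemes treated in \cite{EK}.

For $e\ge1$ define $\lambda_e(n)$ by
\begin{gather}
\lambda_1(n):=n-1,\qquad \lambda_2(n):=\lceil n/2\rceil-1,\\
\lambda_e(n):=\max\Bigl\{c\in\Z_{\ge0}\ :\ c(n-c)\ge\binom{c+e}{e}-1\Bigr\}
\quad\text{for }e\ge3.\notag
\end{gather}
One has $\lambda_e(n)<n$. For fixed $e\ge3$ one has
$\lambda_e(n)\sim(e!\,n)^{1/(e-1)}$.

\begin{thm}\label{main}
Let $X\subset\A^n$ be defined by $r$ polynomials of degree $\le d$, where
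$d\ge2$. Let $\rho\le r$ be the dimension of the vector space spanned by their
homogeneous parts of degree $d$, and put $m:=\rho+1$. Then $X^m$ is divisible
by $\LL^c$, for
\begin{equation}\label{c}
c=\lambda_{d-1}(n)-mr+1.
\end{equation}
In particular, for $d=3$ one has $c=\lceil n/2\rceil-mr$.
\end{thm}

To iterate the argument we must extract roots in families. We call
\emph{colevel function} a rule $v$ which attaches to each variety over $k$ an
element of $\R_{\ge0}\cup\{\infty\}$, subject to the following conditions.
\begin{itemize}
\item[i)] If $h_c(X)\otimes\LL^a$ lies in the thick subcategory generated by
finitely many motives $h_c(Y_i)\otimes\LL^{b_i}$, then
$v(X)+a\ge\min_i(v(Y_i)+b_i)$.
\item[ii)] For every morphism $X\to S$ one has
$v(X)\ge\inf_{s\in S(k)}v(X_s)$.
\item[iii)] For every $X$ one has $2v(X)\ge v(X\times X)$.
\end{itemize}
The infimum of all colevel functions is again one, and we denote it by
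$\gamma$. By i), $\gamma(X)$ depends only on the motive $h_c(X)$, and
$\gamma(X)\ge c$ if $X$ is divisible by $\LL^c$.

\begin{thm}\label{gamma}
The invariant $\gamma$ has the following properties.
\begin{itemize}
\item[1)] If $X\subset\A^n$ is defined by $r$ polynomials of degree $\le d$,
where $d\ge1$, then $\gamma(X)\ge n/2^{d-1}-r$.
\item[2)] If $k=\C$, then for every variety $X$ the groups $H^i_c(X,\Q)$ have
Hodge type $\ge\gamma(X)$.
\item[3)] If $k=\overline{\F}_q$ and the variety $X$ is defined over $\F_q$,
then for $\ell\nmid q$ the eigenvalues of Frobenius on the groups
$H^i_c(X,\Q_\ell)$ are divisible as algebraic integers by $q^c$, for every
rational $c\le\gamma(X)$.
\end{itemize}
\end{thm}

Both theorems start from the classical method of linear spaces, which we need
in a form that allows arbitrary singularities.

\begin{prop}\label{classical}
Let $X\subset\A^n$ be defined by $r$ polynomials of degree $\le e$, where
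$e\ge1$. Then $X$ is divisible by $\LL^{\lambda_e(n)-r+1}$.
\end{prop}

For $r=1$ and $e\ge3$, the exponent is the one found for Chow groups in
\cite{Ot} and \cite{HI}. For $r$ quadrics it is the exponent of Ax and Katz.

\section{The proof of Theorem \ref{main}}

We use the following properties of $\DM$, for which see \cite{CD}, Sections
2.4, 4.3, 14 and 15.
\begin{itemize}
\item[(a)] The functors $f^*$, $f_!$, $\otimes$ satisfy base change and the
projection formula, and $f_!=f_*$ for $f$ proper. A closed immersion $i$ with
open complement $j$ gives triangles $j_!j^*A\to A\to i_!i^*A$. In particular
$h_c$ satisfies excision and the K\"unneth formula, and it ignores nilpotents.
\item[(b)] If $f$ is a torsor under a vector bundle of rank $c$, then
$f_!\one\cong\LL^c$.
\item[(c)] $\DM(S)$ is idempotent complete. If the spectrum of a field $K$ is
a filtered limit of affine varieties $V_\nu$, then $\DM(K)$ is the $2$-colimit
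of the $\DM(V_\nu)$.
\item[(d)] If $\pi$ is a finite universal homeomorphism followed by a finite
\'etale surjection, then $A\to\pi_*\pi^*A$ has a retraction for every $A$.
\item[(e)] If $S$ is smooth and connected over $k$, then
$\Hom(\one,\one)=\Q$ in $\DM(S)$. If $f$ is a morphism between two such
varieties of the same dimension, then $f^!\one\cong\one$.
\end{itemize}
Note that a proper, dominant, generically finite morphism of integral
varieties has the form (d) over a dense open subset of its target. By (a) and
(b), the categories $\sE^c$ are stable under $f^*$ and $f_!$, they decrease
with $c$, and $\sE^a\otimes\sE^b\subset\sE^{a+b}$.

The first lemma says that divisibility can be checked on fibres. Statements of
this kind for Chow groups are in \cite{Vi}.

\begin{lem}\label{fibres}
Let $f:X\to S$ be a morphism of varieties. Suppose that for every point
$s\in S$, closed or not, the fibre of $f$ over an algebraic closure of $k(s)$
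is divisible by $\LL^c$. Then $X$ is divisible by $\LL^c$.
\end{lem}

\begin{proof}
It is enough to show that $A:=f_!\one$ lies in $\sE^c(S)$. By (a) and
noetherian induction, we may assume $S$ integral and affine, and we need only
find a dense open $V\subset S$ with $A|_V\in\sE^c(V)$.

Let $K$ be an algebraic closure of $k(S)$. Its spectrum is the limit of
integral affine varieties $V'$, each finite and surjective over a dense open
subset of $S$. Consider the objects of $\DM(K)$ which are isomorphic to the
pullback of an object of $\sE^c(V')$ for some $V'$. By (c), morphisms and
idempotents descend to some $V'$, so these objects form a thick subcategory.
It contains the generators of $\sE^c(K)$, because varieties over $K$ descend
to some $V'$. Hence it contains $A_K$, by base change and the hypothesis.
Isomorphisms descend as well, so there is a $\pi:V'\to V$ with
$\pi^*(A|_V)\in\sE^c(V')$. After shrinking $V$ we may apply (d). Then $A|_V$
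is a direct summand of $\pi_!\pi^*(A|_V)$, which lies in $\sE^c(V)$.
\end{proof}

\begin{lem}\label{planes}
Let $g_1,\ldots,g_t$ be polynomials on $\A^n$. Suppose that through each point
of $\A^n(k)$ there is an affine $c$-plane on which all the $g_j$ are constant.
Then every $T\subset\A^n$ defined by $g_1,\ldots,g_t$ is divisible by $\LL^c$.
\end{lem}

\begin{proof}
Let $G$ be the Grassmannian of $c$-dimensional subspaces of $k^n$. Let
$P\subset\A^n\times G$ be the closed set of pairs $(x,\Lambda)$ such that all
the $g_j$ are constant on $x+\Lambda$. The projection $\pi:P\to\A^n$ is proper
and surjective.

We claim that $\one\to\pi_*\one$ has a retraction. Choose an irreducible
closed subset of $P$ which is dominant and generically finite over $\A^n$, and
a smooth connected alteration $P'$ of it \cite{dJ}. Let $\sigma:P'\to\A^n$ be
the resulting proper map. The unit $\one\to\sigma_*\one$ factors through
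$\pi_*\one$, so it is enough to split it. By (e),
\begin{equation}
\Hom(\sigma_*\one,\one)=\Hom(\one,\sigma^!\one)\cong\Q.
\end{equation}
The same holds over every dense open $V\subset\A^n$, and restriction to $V$ is
an isomorphism on these groups. By (d) there is a retraction over some $V$. It
therefore extends to $\A^n$. The composite of the extension with the unit is a
rational number by (e), and this number is $1$ because it is $1$ over $V$.
This proves the claim.

By base change, $h_c(T)$ is a direct summand of $h_c(\pi^{-1}T)$. Let $Q$ be
the total space of the universal quotient bundle on $G$. The map
$\A^n\times G\to Q$ is a torsor under a vector bundle of rank $c$. The set
$\pi^{-1}T$ is stable under $(x,\Lambda)\mapsto(x+u,\Lambda)$ for
$u\in\Lambda$, so it is the inverse image of a locally closed subset
$T'\subset Q$. By (b), $h_c(\pi^{-1}T)\cong h_c(T')\otimes\LL^c$.
\end{proof}

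\begin{lem}\label{exist}
Let $g$ be a polynomial of degree $\le e$ on $\A^n$. Through each point
$x\in\A^n(k)$ there is an affine plane of dimension $c=\lambda_e(n)$ on which
$g$ is constant.
\end{lem}

\begin{proof}
We may assume $c\ge1$. We need a $c$-dimensional subspace of $k^n$ on which
the homogeneous parts of degrees $1,\ldots,e$ of $u\mapsto g(x+u)$ vanish. The
linear part vanishes on a subspace of dimension $n-1$, which settles $e=1$. A
quadratic form on that subspace vanishes on a subspace of dimension
$\lfloor(n-1)/2\rfloor=\lceil n/2\rceil-1$, which settles $e=2$.

For $e\ge3$ we need a $(c-1)$-plane in $\P^{n-2}$ on which $e-1$ given forms
of degrees $2,\ldots,e$ vanish. By \cite{DM}, Th\'eor\`eme 2.1, it exists if
\begin{equation}
c(n-1-c)\ge\sum_{i=2}^e\binom{c+i-1}{i}\quad\text{and}\quad n\ge2c+e-1.
\end{equation}
The first inequality is the one which defines $\lambda_e(n)$. It implies the
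second, because the terms $i=2,3$ of the sum add up to
$c(c+1)(c+5)/6\ge c(c+1)$, and each further term is $\ge c$.
\end{proof}

We record two reductions. Let $X$ be defined by $f_1,\ldots,f_r$. Then
\begin{equation}\label{strata}
h_c(X)\ \text{lies in the thick subcategory generated by the}\ h_c(X_J).
\end{equation}
Indeed, if $J$ is maximal among the indices of the strata which make up $X$,
then $S_J=X\cap X_J$ is closed in $X$. So $h_c(X)$ is a successive extension
of motives $h_c(S_J)$. In turn $S_J$ is open in $X_J$, and its complement is
the union of the $S_{J'}$ with $J'\supsetneq J$. Descending induction on $J$
gives \eqref{strata}.

The second reduction is the Cayley trick. Let $Z\subset\A^N$ be the common
zero locus of $g_1,\ldots,g_t$, with $t\ge1$, and put
\begin{equation}\label{W}
W:=\Bigl\{(x,y)\in\A^N\times\P^{t-1}\ :\ \sum_jy_jg_j(x)\ne0\Bigr\}.
\end{equation}
The fibre of $W$ over $x\notin Z$ is the affine space $\sum_jy_jg_j(x)=1$. So
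$W\to\A^N\setminus Z$ is a torsor under a vector bundle of rank $t-1$, and
excision gives a triangle
\begin{equation}\label{cayley}
h_c(W)\otimes\LL^{1-t}\longrightarrow\LL^N\longrightarrow h_c(Z).
\end{equation}
Hence if $W$ is divisible by $\LL^c$ with $c\le N$, then $Z$ is divisible by
$\LL^{c-t+1}$.

\begin{proof}[Proof of Proposition \ref{classical}]
For $r=1$, combine Lemmas \ref{planes} and \ref{exist}. In general, by
\eqref{strata} we may assume $X=X_J$, and the case $J=\emptyset$ is trivial.
Form $W$ as in \eqref{W}, with $t=|J|\le r$. Each geometric fibre of
$W\to\P^{t-1}$ is defined by one polynomial of degree $\le e$. We apply the
case $r=1$, over the field of that fibre. By Lemma \ref{fibres}, $W$ is
divisible by $\LL^{\lambda_e(n)}$, and \eqref{cayley} finishes the proof.
\end{proof}

We come to the differencing step.

\begin{lem}\label{weyl}
Let $K$ be an algebraically closed field, and let
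$g_1,\ldots,g_m\in K[X_1,\ldots,X_n]$ have degree $\le d$. Suppose that their
homogeneous parts $G_1,\ldots,G_m$ of degree $d$ are linearly dependent. Then
there is a surjective linear map $(\A^n)^m\to(\A^n)^{m-1}$ such that
\begin{equation}\label{sum}
g_1(x_1)+\cdots+g_m(x_m)
\end{equation}
has degree $\le d-1$ on each of its geometric fibres.
\end{lem}

\begin{proof}
Write a nontrivial linear relation in the form $\sum_ia_i^dG_i=0$, with
$a_i\in K$. We may assume $a_m\ne0$. Take new linear coordinates
$(z_1,\ldots,z_{m-1},u)$ by putting
\begin{equation}
x_i=z_i+a_iu\quad(i<m),\qquad x_m=a_mu.
\end{equation}
The part of \eqref{sum} of degree $d$ in $u$ is
$\sum_iG_i(a_iu)=\sum_ia_i^dG_i(u)=0$. So the projection to
$(z_1,\ldots,z_{m-1})$ has the required property.
\end{proof}

We can now prove Theorem \ref{main}. By \eqref{strata} and the K\"unneth
formula, it is enough to treat a product
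\begin{equation}
Z=X_{J_1}\times\cdots\times X_{J_m}\subset(\A^n)^m.
\end{equation}
This is the common zero locus of the $t\le mr$ polynomials $f_j(x_i)$, where
$1\le i\le m$ and $j\in J_i$. The case $t=0$ is trivial. Otherwise, form
$W\subset\A^{mn}\times\P^{t-1}$ as in \eqref{W}.

Let $y=(y_{ij})$ be a point of $\P^{t-1}$ with values in an algebraically
closed field $K$. The fibre $W_y$ is the locus where \eqref{sum} does not
vanish, for
\begin{equation}
g_i=\sum_{j\in J_i}y_{ij}f_j.
\end{equation}
The parts of degree $d$ of the $g_i$ are $m=\rho+1$ elements of a $K$-vector
space of dimension $\rho$, so Lemma \ref{weyl} applies. It gives a map
$W_y\to\A_K^{(m-1)n}$, each geometric fibre of which is a subscheme of $\A^n$
defined by one polynomial of degree $\le d-1$. By Proposition \ref{classical}
these fibres are divisible by $\LL^{\lambda_{d-1}(n)}$. By Lemma \ref{fibres},
applied over $K$, so is $W_y$. This holds for every $y$, so by Lemma
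\ref{fibres} again, $W$ is divisible by $\LL^{\lambda_{d-1}(n)}$. By
\eqref{cayley}, $Z$ is divisible by $\LL^{\lambda_{d-1}(n)-t+1}$. As
$t\le mr$, Theorem \ref{main} follows.

\section{The proof of Theorem \ref{gamma}}

We begin with assertion 1). Put $c_d:=n/2^{d-1}-1$. We first show, by
induction on $d$, that $\gamma(X)\ge c_d$ if $X$ is defined by one polynomial
$f$ of degree $\le d$. For $d=1$ this follows from Proposition
\ref{classical}.

Let $d\ge2$. By \eqref{strata} and i), and since $\gamma(\A^n)\ge n$, we may
assume that $X$ is the zero locus of $f$. Form $W\subset\A^{2n}\times\P^1$ for
the two equations $f(x_1),f(x_2)$ of $X\times X$. For $y\in\P^1(k)$, apply
Lemma \ref{weyl} to $y_1f$ and $y_2f$. It gives a map $W_y\to\A^n$ whose
fibres are defined by one polynomial of degree $\le d-1$ in $n$ variables. By
induction and two applications of ii), we get $\gamma(W)\ge c_{d-1}$. By
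\eqref{cayley} and i), $\gamma(X\times X)\ge c_{d-1}-1$. By iii),
\begin{equation}
\gamma(X)\ge\frac{c_{d-1}-1}{2}=c_d.
\end{equation}

For $r$ polynomials we reduce in the same way to $X=X_J$ with $J$ nonempty,
and we form $W\subset\A^n\times\P^{|J|-1}$. By ii) and the case of one
polynomial, $\gamma(W)\ge c_d$. By \eqref{cayley} and i),
$\gamma(X)\ge c_d-r+1$. This is assertion 1).

For assertion 2), let $\alpha(X)$ be the supremum of the integers $c$ with
${\rm Fil}^cH^\star_c(X,\C)=H^\star_c(X,\C)$. It is $\ge0$, and we must see
that it is a colevel function. There is an exact tensor functor from
$\DM(\C)$ to the derived category of mixed Hodge structures which sends
$h_c(X)$ to the compact cohomology of $X$ (\cite{Tu}, and \cite{Sa2} for the
agreement with Deligne's Hodge structure). The complexes whose cohomology has
Hodge type $\ge c$ form a thick subcategory, and $\LL$ raises the Hodge type
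by $1$. This gives i). The K\"unneth formula gives iii).

For ii), suppose that all fibres of $f:X\to S$ have Hodge type $\ge c$. We use
the theory of \cite{Sa1}. By excision we may assume that $S$ is smooth and
connected, of dimension $s$, and that each $V=R^if_!\Q$ is an admissible
variation of mixed Hodge structure. Then ${\rm Fil}^cV=V$, so
${\rm Fil}^{1-c}V^\vee=0$. The Hodge filtration on $H^\star(S,V^\vee)$ comes
from the logarithmic de Rham complex of the canonical extension of $V^\vee$ to
a normal crossings compactification. The step ${\rm Fil}^a$ of this complex
has terms $\Omega^j(\log)\otimes{\rm Fil}^{a-j}$ with $0\le j\le s$, so it
vanishes for $a>s-c$. By Poincar\'e duality, $H^\star_c(S,V)$ has Hodge type
$\ge c$. The Leray spectral sequence now gives $\alpha(X)\ge c$.

For assertion 3), let $X$ be a variety over $k=\overline{\F}_p$, and choose a
model over a finite field $\F_q$. Let $\varphi(X)$ be the supremum of the
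$c\in\Q$ such that all Frobenius eigenvalues on $H^\star_c(X,\Q_\ell)$ are
$q^c$ times algebraic integers. It does not depend on the model, and the
supremum is attained when it is finite. Again we must see that $\varphi$ is a
colevel function. Deligne's integrality theorem (\cite{De}, 5.2.2) says that
if the Frobenius eigenvalues of a constructible $\overline{\Q}_\ell$-sheaf at
all closed points are algebraic integers, then so are those on its compact
cohomology. Applied to the constant sheaf it gives $\varphi\ge0$. Applied to
the sheaves $R^if_!\overline{\Q}_\ell$, twisted by the character of the ground
field which sends Frobenius to $q^{-c}$, it gives ii). A relation as in i)
descends to a finite field, by the argument in the proof of Lemma
\ref{fibres}. There we apply the $\ell$-adic realization (\cite{CD2}, 7.2),
which is exact and commutes with $f_!$ and $\otimes$, and we obtain i). The
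K\"unneth formula gives iii). Theorem \ref{gamma} is proved.

\section{The projective case}

Let now $f_1,\ldots,f_r$ be homogeneous, of positive degrees $\le d$, where
$d\ge2$. Let $Y\subset\P^{n-1}$ be their reduced zero locus, and put
$U:=\P^{n-1}\setminus Y$. The integers $m$ and $c$ are those of Theorem
\ref{main}.

\begin{thm}\label{proj}
The variety $U^m$ is divisible by $\LL^c$, and $\gamma(U)\ge n/2^{d-1}-r$.
\end{thm}

\begin{proof}
Let $\widetilde U\subset\A^n$ be the complement of the cone over $Y$. It is
defined by $f_1,\ldots,f_r$, and it is the complement of the zero section in a
line bundle over $U$. So with $A:=h_c(\widetilde U)$ and $B:=h_c(U)$ we have a
triangle
\begin{equation}\label{cone}
A\longrightarrow B\otimes\LL\longrightarrow B.
\end{equation}
Let $C$ be an effective motive with $A\otimes C\in\sE^c(k)$. If
$B\otimes C\in\sE^j(k)$ with $j<c$, then \eqref{cone} shows that
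$B\otimes C\in\sE^{j+1}(k)$. Starting from $j=0$, we get
$B\otimes C\in\sE^c(k)$. By Theorem \ref{main}, $A^{\otimes m}\in\sE^c(k)$.
Replacing the factors $A$ by $B$ one at a time, we get
$B^{\otimes m}\in\sE^c(k)$.

Similarly, \eqref{cone} and i) give
$\gamma(U)\ge\min(\gamma(\widetilde U),\gamma(U)+1)$. Hence
$\gamma(U)\ge\gamma(\widetilde U)$, and Theorem \ref{gamma} applies.
\end{proof}

To obtain algebraic cycles we pass to Chow motives. These form a full
subcategory of $\DM(k)$, in which $h(Z)=h_c(Z)$ for $Z$ smooth and projective,
and
\begin{equation}\label{chow}
\Hom(\LL^j,h(Z))=\CH^j(Z),\qquad\Hom(h(Z),\LL^j)=\CH_j(Z).
\end{equation}
For Chow motives $M,M'$ one has $\Hom(M,M'[i])=0$ for $i>0$. The next lemma
is a standard consequence of Bondarko's weight structures, cf.\ \cite{BoS}.

\begin{lem}\label{pure}
A Chow motive $M$ which lies in $\sE^c(k)$ is a direct summand of
$h(Z)\otimes\LL^c$, for some smooth projective $Z$, not necessarily connected.
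\end{lem}

\begin{proof}
Let $\sH$ be the category of all such direct summands. We first check that it
generates $\sE^c(k)$ as a thick subcategory. By \cite{dJ}, an integral variety
has a dense open subset $V$ with a cover $V'\to V$ as in (d), where $V'$ is
dense and open in a smooth projective variety. Then $h_c(V)$ is a direct
summand of $h_c(V')$, and we conclude by excision and induction on the
dimension.

By \cite{Bo}, 4.3.2 and 5.2.2, $\sH$ is therefore the heart of a bounded
weight structure on $\sE^c(k)$. Explicitly, let $\sE_-$, resp.\ $\sE_+$, be
the closure under extensions and direct summands of the $\sH[i]$ with $i\le0$,
resp.\ $i\ge0$. Then $\sE_-\cap\sE_+=\sH$, and there are triangles
\begin{equation}
A\to M\to B[1],\qquad A'[-1]\to M\to B',
\end{equation}
with $A,A'\in\sE_-$ and $B,B'\in\sE_+$. As $M$ is a Chow motive, the maps
$M\to B[1]$ and $A'[-1]\to M$ vanish. So $M$ is a direct summand of both $A$
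and $B'$, and it lies in $\sH$.
\end{proof}

Suppose from now on that $Y$ is smooth and nonempty, of pure dimension $N$,
with hyperplane class $H$. The degree of $z\in\CH_j(Y)$ is
$\deg(z\cdot H^j)$. The \emph{primitive motive} $M$ of $Y$ is the image of the
projector
\begin{equation}
\Pi:=\Delta_Y-\frac1{\deg Y}\sum_{i=0}^NH^i\times H^{N-i}.
\end{equation}
If $Y$ is a complete intersection, the cohomology of $M$ is the primitive part
of $H^N(Y)$.

\begin{thm}\label{cycles}
Suppose $c\ge0$. Then the following hold.
\begin{itemize}
\item[1)] The Chow motive $M^{\otimes m}$ is a direct summand of
$h(Z)\otimes\LL^c$, for some smooth projective $Z$.
\item[2)] The subspace $H^\star(M)^{\otimes m}$ of the $\ell$-adic or Betti
cohomology of $Y^m$ is supported on a closed subset of codimension $\ge c$.
\item[3)] Let $z_1,\ldots,z_m$ be cycles on $Y$, each of pure dimension and of
degree zero. If $\sum_i\dim z_i<c$, or if $\sum_i{\rm codim}\,z_i<c$, then
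$z_1\times\cdots\times z_m=0$ in $\CH(Y^m)$.
\end{itemize}
\end{thm}

\begin{proof}
The classes $H^i$ give decompositions
\begin{equation}
h(\P^{n-1})=\bigoplus_{i=0}^{n-1}\LL^i,\qquad
h(Y)=M\oplus\bigoplus_{i=0}^N\LL^i.
\end{equation}
The restriction map is the identity on $\LL^i$ for $i\le N$, and it is zero on
$\LL^i$ for $i>N$. By excision, $M[-1]$ is a direct summand of $h_c(U)$. So
$M^{\otimes m}\in\sE^c(k)$ by Theorem \ref{proj}, and 1) follows from Lemma
\ref{pure}.

By 1), the projector $\Pi^{\otimes m}$ factors through a morphism
$h(Z)\otimes\LL^c\to h(Y^m)$. Such a morphism is a cycle of dimension $mN-c$
on $Z\times Y^m$. The image of its support in $Y^m$ has codimension $\ge c$,
and it supports the image of $\Pi^{\otimes m}$ in cohomology. This gives 2).

The projector $\Pi$ is symmetric, and it fixes the cycles of degree zero. So
$z_1\times\cdots\times z_m$ may be viewed in $\Hom(M^{\otimes m},\LL^a)$, where
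$a$ is its dimension, and also in $\Hom(\LL^b,M^{\otimes m})$, where $b$ is
its codimension. By 1) and \eqref{chow}, these groups are direct summands of
$\CH_{a-c}(Z)$ and $\CH^{b-c}(Z)$. They vanish for $a<c$ and $b<c$
respectively, which gives 3).
\end{proof}

Voevodsky's conjecture (\cite{Vo}, 4.2) asserts that a numerically trivial
cycle $z$ on a smooth projective variety has an exterior power
$z\times\cdots\times z$ which vanishes in the rational Chow group. Such a
cycle has degree zero. So Theorem \ref{cycles} proves the conjecture for the
cycles on $Y$ of dimension or codimension $<c/m$. If $Y$ is cut out by $\rho$
cubics and $r-\rho$ quadrics, this includes all dimensions and codimensions
less than $n/(2\rho+2)-r$. For one cubic we have $m=2$ and $n=N+2$, and we
obtain the following.

\begin{cor}\label{cubic}
Let $Y$ be a smooth cubic hypersurface of dimension $N\ge1$ over an
algebraically closed field, with primitive motive $M$.
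\begin{itemize}
\item[1)] The Chow motive $M\otimes M$ is $\LL^{\lceil N/2\rceil-1}$ times an
effective Chow motive. The group
$H^N_{\rm prim}(Y)\otimes H^N_{\rm prim}(Y)$ is supported in codimension
$\ge\lceil N/2\rceil-1$ on $Y\times Y$.
\item[2)] If $z,z'$ are cycles of degree zero on $Y$ whose dimensions, or
whose codimensions, add up to at most $(N-3)/2$, then $z\times z'=0$ in
$\CH(Y\times Y)$.
\item[3)] Voevodsky's conjecture holds for the cycles on $Y$ of dimension or
codimension $\le(N-3)/4$.
\end{itemize}
\end{cor}

\section{Concluding remarks}

\subsection{Comparison of the exponents}
For a smooth cubic of dimension $N$, the generalized Hodge conjecture predicts
that $H^N_{\rm prim}\otimes H^N_{\rm prim}$ has coniveau $2\mu\sim2N/3$.
Linear spaces on each factor give $2\lambda_3(N+2)\sim2\sqrt{6N}$, and
Corollary \ref{cubic} gives $\lceil N/2\rceil-1$. For $N=1000$ the three
numbers are $666$, $142$ and $499$. In that example, \cite{Ot} shows that the
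cycles of degree zero and dimension $\le70$ vanish, and Corollary \ref{cubic}
shows that those of dimension $\le249$ have square zero. For small $N$ the
linear spaces give the better exponent.

\subsection{Two cases in which $\mu$ is reached}
Let $X$ be defined by polynomials of degrees $d_1,\ldots,d_r$, with arbitrary
singularities. If all $d_j=2$, then $X$ is divisible by $\LL^\mu$ by
Proposition \ref{classical}. If $n>\sum_jd_j$, then for each $x$ the
homogeneous parts of positive degree of the polynomials $u\mapsto f_j(x+u)$
are fewer than $n$ in number, so they have a common zero in $\P^{n-1}$. By
Lemma \ref{planes}, $X$ is divisible by $\LL$. So for quadrics, and whenever
$\mu=1$, the theorem of \cite{EK} is the realization of a divisibility of
motives. The second case extends the motivic proof of \cite{BEL} from one
equation to several.

\subsection{What remains open}
There are two gaps between our results and the divisibility of $X$ by
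$\LL^\mu$. The first is the constant. Each differencing costs a factor $2$, so
we obtain $2^{d-1}$ where one expects $d$. The second is the extraction of
roots. We do not know whether divisibility of $M\otimes M$ by $\LL^{2c}$
implies divisibility of $M$ by $\LL^c$, although the corresponding statements
for Hodge structures and for Frobenius eigenvalues are obvious. This is the
reason for condition iii) in the definition of $\gamma$. A positive answer
would turn Corollary \ref{cubic} into the equality $\CH_j(Y)=\Q$ for
$j\le N/4-O(1)$.

\end{document}
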